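\documentclass[11pt]{amsart}
\calclayout
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\mathrm{d}}

\title{Orbit closures for the wind-tree model in almost every direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the closures of billiard orbits in the periodic wind-tree model. For all sizes of the obstacles and almost every direction, we prove that every orbit closure has Hausdorff dimension at most $2-\delta$ and that almost every orbit closure has dimension at least $1+\delta$, where $\delta>0$ is an absolute constant. Outside a countable set of obstacle sizes, the lower bound holds for every orbit that avoids the corners. An upper bound below $2$ was previously obtained by Tumarkin for a countable family of self-similar flows. We also show that a continuous invariant function with values in a $2$-torus determines orbit closures and ergodic invariant Radon measures up to a bounded number of possibilities.
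\end{abstract}

\maketitle

\section{Introduction}

Given $a,b\in(0,1)$, place an $a\times b$ rectangle with horizontal and vertical sides around each point of $\Z^2$. The billiard in the complement $W(a,b)$ of these obstacles is the periodic Ehrenfest wind-tree model of Hardy and Weber \cite{HW}. Its flow in direction $\theta$ unfolds to a straight-line flow on an infinite translation surface $X_\infty(a,b)$, whose quotient by $\Z^2$ is a compact surface $X(a,b)$ of genus $5$.

For all $a,b$ and almost every $\theta$, the flow has diffusion rate $2/3$ (Delecroix, Hubert and Leli\`evre \cite{DHL}) and is recurrent (Avila and Hubert \cite{AH}), but it is not ergodic and has no dense orbit (Fr\k{a}czek and Ulcigrai \cite{FU}). Tumarkin \cite{T2} asked what the orbit closures and the ergodic components are. His main theorem states that all orbit closures have Hausdorff dimension less than $2$, provided that the rotated surface $r_{\pi/2-\theta}X(a,b)$ lies on a closed Teichm\"uller geodesic and one of the two classes defining the cover is unstable. For given $a,b$, at most countably many directions satisfy this hypothesis. The papers \cite{T1,ACRT} treat a complementary self-similar case, in which the pseudo-Anosov map lifts to the cover and the flow is ergodic.

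Our main result covers all parameters and almost every direction, with uniform bounds on both sides. Orbits are two-sided, and an orbit (or a point on it) is \emph{regular} if it never hits a corner. Closures may be taken in $X_\infty(a,b)$ or in the table, since the dimensions agree.

\begin{thm}\label{thm:main}
There is an absolute constant $\delta>0$ such that for all $a,b\in(0,1)$ and almost every $\theta$, the billiard flow on $W(a,b)$ in direction $\theta$ has the following properties.
\begin{enumerate}[(i)]
\item Every orbit closure has Hausdorff dimension at most $2-\delta$. In fact its bounded subsets have upper box dimension at most $2-\delta$.
\item The orbit closure of Lebesgue almost every point has Hausdorff dimension at least $1+\delta$. If $[\Q(a,b):\Q]>2$, this holds for every regular point.
\item The orbit closure of every point in a residual set has Hausdorff dimension at most $4/3$.
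\end{enumerate}
\end{thm}

The degree in (ii) may be infinite, so the condition excludes only countably many pairs $(a,b)$. Our second result answers both questions of \cite{T2} up to a bounded ambiguity. Here invariant measures are understood to be concentrated on the regular points.

\begin{thm}\label{thm:fibres}
There is an absolute constant $D$ such that for all $a,b\in(0,1)$ and almost every $\theta$, there is a continuous flow-invariant map $h$ from $X_\infty(a,b)$ to a $2$-torus with the following properties.
\begin{enumerate}[(i)]
\item Each fibre of $h$ contains at most $D$ distinct closures of regular orbits.
\item Each ergodic invariant Radon measure is carried by one fibre of $h$. Up to scaling, each fibre carries at most $2D$ such measures.
\end{enumerate}
\end{thm}

Part (ii) applies in particular to the ergodic components of Lebesgue measure. The upper bound in Theorem \ref{thm:main} comes from a criterion for arbitrary covers. It uses the Teichm\"uller flow $g_t$ and the norm on cohomology defined in \eqref{eq:norm}.

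\begin{thm}\label{thm:criterion}
Let $K$ be a compact subset of a stratum $\cH$ and let $0\le\eps<\lambda$. There is $\delta=\delta(K,\lambda-\eps)>0$ with the following property. Suppose that $(M,\omega)\in\cH$ and $0\ne\alpha\in H^1(M,\R)$ satisfy
\begin{equation}\label{eq:hyp}
\limsup_{n\to\infty}\frac1n\log\|\alpha\|_{g_n\omega}\le-\lambda,
\qquad
\limsup_{N\to\infty}\frac1N\#\{0\le n<N: g_n\omega\notin K\}\le\eps.
\end{equation}
Let $\tilde M\to M$ be a connected cover on which the pullback of $\alpha$ has integer periods. Then every bounded subset of an orbit closure of the vertical flow on $\tilde M$ has upper box dimension at most $2-\delta$.
\end{thm}

\begin{rem}
Theorem \ref{thm:criterion} contains the main theorem of \cite{T2}; see Remark \ref{rem:covers}. The constants $\delta$ and $D$ come from compactness arguments and are not explicit. We do not compute the exact dimension of a typical orbit closure, and we do not decide whether a typical fibre of $h$ is a single orbit closure.
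\end{rem}

The use of stable classes to obstruct ergodicity goes back to \cite{FU,FH}. The continuous invariant functions, and the idea of finding gaps in their level sets, are due to Tumarkin \cite{T2}. We obtain these functions as limits of Lipschitz primitives. This is a non-stationary form of the Franks--Shub construction, which Fathi \cite{Fathi} and Boyland \cite{Boyland} applied to pseudo-Anosov maps, and it is closely related to Bufetov's finitely additive measures \cite{Bufetov}. In place of self-similarity we use Pliss's lemma \cite{Pliss} and compactness. They give gaps at a positive proportion of scales, which is mean porosity in the spirit of \cite{KR}.

The lower bound starts from the symmetric cylinders that give recurrence in \cite{HLT,AH}, and uses them to build a branching family of points on a single orbit. For Theorem \ref{thm:fibres} we cover any finite subset of a fibre by boundedly many thin rectangles. These play the role of the towers in the classical bound on the number of ergodic measures of an interval exchange.

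Sections \ref{sec:background} and \ref{sec:covers} collect the background on translation surfaces and on the wind-tree cover. The invariant functions are built in Section \ref{sec:invariant}. The upper bounds are proved in Section \ref{sec:upper}, the lower bound in Section \ref{sec:lower}, and Theorem \ref{thm:fibres} in Section \ref{sec:fibres}.

\section{Background on translation surfaces}\label{sec:background}

Let $(M,\omega)$ be a compact translation surface of unit area and genus at least $2$. We write $\cH$ for its stratum of unit-area surfaces and $\hat M$ for the universal cover of the closed surface $M$. The vertical and horizontal flows, on $M$ or on a cover, are $\varphi_t$ and $\psi_t$. A \emph{segment} is always assumed to avoid the singular points. A \emph{rectangle} is an isometrically immersed closed Euclidean rectangle with horizontal and vertical sides, with singular points allowed only at its corners.

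The group $SL(2,\R)$ acts by changing $\omega$ on the fixed surface $M$. We put $g_t=\mathrm{diag}(e^t,e^{-t})$ and write $r_\theta$ for rotation by $\theta$. If $g_t\omega$ returns to some compact set at arbitrarily large times, then $\omega$ has no vertical saddle connection. In a direction without saddle connections, every non-singular point has an infinite half-orbit, and every infinite half-orbit is dense \cite{Keane}.

\subsection{A norm on cohomology}
For $\alpha\in H^1(M,\R)$ set
\begin{equation}\label{eq:norm}
\|\alpha\|_\omega=\sup_c\frac{|\alpha(c)|}{\mathrm{length}_\omega(c)},
\end{equation}
where $c$ ranges over non-constant closed rectifiable curves. When $\omega$ is fixed, we write $d_n$, $\Delta_n$ and $\|\cdot\|_n$ for the distance on $\hat M$, the diameter of $M$ and the norm defined by $g_n\omega$. Applying $g_t$ changes lengths, and hence each of these quantities, by a factor between $e^{-|t|}$ and $e^{|t|}$.

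If $\omega^j\to\omega$ in $\cH$, we always realise the $\omega^j$ on $M$, with the same singular points, so that the identity $(M,\omega)\to(M,\omega^j)$ is affine on each triangle of a fixed triangulation and has derivative tending to the identity. In particular the norm is continuous. For each compact $K\subset\cH$ we obtain constants $C_K,\rho_K>0$ such that on every surface in $K$:
\begin{enumerate}
\item[(K1)] the diameter is at most $C_K$, and $M$ is covered by at most $C_K$ rectangles with side lengths in $[\rho_K,1]$;
\item[(K2)] every horizontal segment of length $1$ in $\hat M$ contains the horizontal diameter of a Euclidean disc of radius $\rho_K$;
\item[(K3)] $H^1(M,\Z)$ has a basis of classes of norm at most $C_K$, and its non-zero elements have norm at least $\rho_K$.
\end{enumerate}

\subsection{Generic directions}
We use two general theorems on the $SL(2,\R)$ action.

\begin{thm}[\cite{EM} and Theorems 2.1 and 2.3 in \cite{EMM}]\label{thm:EMM}
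Every $SL(2,\R)$-orbit closure $\cN\subset\cH$ is the support of an affine invariant probability measure $\nu_\cN$, which is ergodic for $g_t$. If $\nu_{\cN_j}$ converges in the weak-$*$ topology, then the limit is $\nu_\cN$ for an orbit closure $\cN$ that contains $\cN_j$ for all large $j$.
\end{thm}

Let $\cN=\overline{SL(2,\R)\omega}$. We call $\omega$ \emph{Birkhoff generic} if $\frac1T\int_0^T f(g_t\omega)\,\ud t\to\int f\,\ud\nu_\cN$ for all $f\in C_c(\cH)$. The convergence then extends to bounded continuous functions on $\cN$. We call $\omega$ \emph{Oseledets generic} for a continuous invariant subbundle of the Hodge bundle over $\cN$ if the forward Oseledets filtration of the Kontsevich--Zorich cocycle on that subbundle exists at $\omega$, with the exponents and multiplicities of $\nu_\cN$.

\begin{thm}[Theorems 1.1 and 1.2 in \cite{CE}]\label{thm:CE}
For every $\omega$, every such subbundle and almost every $\theta$, the surface $r_\theta\omega$ is Birkhoff and Oseledets generic.
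\end{thm}

If $\omega$ is Birkhoff generic, there is a compact set that the geodesic visits within time $o(t)$ of each time $t$. Hence $\Delta_n=e^{o(n)}$. The Hodge norm also changes by a factor of at most $e^{|t|}$ under $g_t$ \cite{Forni}, and it is comparable to \eqref{eq:norm} on compact sets. The two norms therefore give the same Lyapunov exponents along Birkhoff generic geodesics.

\subsection{Pliss's lemma}
We need a forward and a backward form of the lemma of \cite{Pliss}.

\begin{lemma}\label{lem:pliss}
Let $(c_k)_{k\ge0}$ satisfy $c_k\le1$ and $\liminf\frac1N\sum_{k<N}c_k\ge\kappa>0$. Then each of the sets
\[
\Big\{n:\sum_{k=n}^{m-1}c_k\ge0\text{ for all }m>n\Big\},\qquad
\Big\{n:\sum_{k=m}^{n-1}c_k\ge0\text{ for all }0\le m<n\Big\}
\]
has lower density at least $\kappa$.
\end{lemma}
\begin{proof}
Put $S_n=\sum_{k<n}c_k$. The sequences $\min_{m\ge n}S_m$ and $\max_{m\le n}S_m$ are non-decreasing, grow by at most $1$ at each step, and are at least $\kappa n-o(n)$. The first can grow between $n$ and $n+1$ only if $n$ is in the first set. The second can grow between $n-1$ and $n$ only if $n$ is in the second set.
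\end{proof}

\section{The wind-tree cover}\label{sec:covers}

\subsection{Unfolding}
Take four copies of the closed table $W(a,b)$, indexed by $(\epsilon_1,\epsilon_2)\in\{\pm1\}^2$, with coordinates $(\epsilon_1x,\epsilon_2y)$. Glue the copies that differ only in $\epsilon_1$ along the vertical sides of the obstacles, and those that differ only in $\epsilon_2$ along the horizontal sides. The result is $X_\infty=X_\infty(a,b)$. Its projection to the table is proper, is isometric on each copy, and sends straight lines to billiard trajectories.

The quotient $X=X(a,b)=X_\infty/\Z^2$ has genus $5$ and four double zeros, one for each corner of the obstacle. When we regard it as a point of a stratum, we rescale it and its covers so that $X$ has unit area. The horizontal and vertical displacements of lifted loops define classes $\gamma_1,\gamma_2\in H^1(X,\Z)$, and $\pi_1(X_\infty)=\ker\gamma_1\cap\ker\gamma_2$. The maps
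\[
\tau_h(x,y,\epsilon_1,\epsilon_2)=(-x,y,-\epsilon_1,\epsilon_2),\qquad
\tau_v(x,y,\epsilon_1,\epsilon_2)=(x,-y,\epsilon_1,-\epsilon_2)
\]
are commuting translations of $X$. They make $X$ an unramified fourfold cover of a surface in $\cH(2)$. The spaces
\[
E_1=\{\zeta\in H^1(X,\R):-\tau_h^*\zeta=\tau_v^*\zeta=\zeta\},\qquad
E_2=\{\zeta\in H^1(X,\R):\tau_h^*\zeta=-\tau_v^*\zeta=\zeta\}
\]
are rational symplectic planes which define invariant subbundles, and $\gamma_i\in E_i$ (see \cite{DHL}).

\subsection{Orbit closures in moduli space}
Let $\cN(a,b)$ be the $SL(2,\R)$-orbit closure of $X(a,b)$, let $\nu_{a,b}$ be its affine measure, and let $\cG$ be the closure of the union of all $\cN(a,b)$. The surfaces $X(a,b)$ form a connected family of unramified covers of surfaces in $\cH(2)$, so the genus two classification applies to $\cG$.

\begin{thm}[\cite{Calta,McMullen} and Corollary 1 in \cite{DHL}]\label{thm:known}
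Every $SL(2,\R)$-orbit in $\cG$ is closed or dense in $\cG$, and $\cN(a,b)=\cG$ if $[\Q(a,b):\Q]>2$. For all $a,b$, the Lyapunov exponents of $\nu_{a,b}$ are $\pm1,\pm\frac23,\pm\frac23,\pm\frac13,\pm\frac13$, and those on each $E_i$ are $\pm\frac23$.
\end{thm}

All our uniform constants come from the fact that
\[
\cP=\{\nu_{a,b}:a,b\in(0,1)\}\quad\text{is weak-$*$ compact.}
\]
Indeed, by Theorem \ref{thm:EMM} a limit of measures $\nu_{a_j,b_j}$ is a probability measure $\nu_\cN$ with $\cN(a_j,b_j)\subset\cN\subset\cG$ for large $j$. By Theorem \ref{thm:known}, $\cN$ equals $\cG$ or $\cN(a_j,b_j)$, so $\nu_\cN\in\cP$. In particular $\cP$ is tight.

We call $\theta$ \emph{generic} if $\omega=r_{\pi/2-\theta}X(a,b)$ is Birkhoff generic, and Oseledets generic for $E_1$ and $E_2$. Almost every $\theta$ is generic by Theorem \ref{thm:CE}. We prove Theorems \ref{thm:main} and \ref{thm:fibres} for every generic $\theta$, working with the vertical flow of $\omega$.

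For each $\eps>0$ there is a compact set $K_\eps$, independent of $a$, $b$ and the generic direction $\theta$, such that
\begin{equation}\label{eq:tight}
\{n\in\N:g_n\omega\notin K_\eps\}\text{ has upper density at most }\eps.
\end{equation}
To see this, take a relatively compact open set $O$ with $\nu(O)\ge1-\eps$ for all $\nu\in\cP$, and put $K_\eps=\bigcup_{|t|\le1}g_t\overline O$.

By (K3) the integer class $\gamma_i$ is not contracted, so the stable line of $E_i$ is not $\R\gamma_i$. Fix an integer class $\beta_i\in E_i\setminus\R\gamma_i$ and let $\alpha_i$ be the stable class in $\beta_i+\R\gamma_i$. Then $\alpha_i$ has integer periods on $X_\infty$, and
\begin{equation}\label{eq:exponents}
\lim_{n\to\infty}\frac1n\log\|\alpha_i\|_n=-\frac23,\qquad
\lim_{n\to\infty}\frac1n\log\|\gamma_i\|_n=\frac23.
\end{equation}

\subsection{The half-turn}
The translation $\sigma=\tau_h\tau_v$ is induced by the half-turn of the table about any point of $\Z^2$. It acts by $-1$ on $E_1\oplus E_2$.

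\begin{lemma}\label{lem:sigma}
The involution $\sigma$ can be defined on every surface in $\cG$, compatibly with the $SL(2,\R)$ action, so that its action on homology is locally constant.
\end{lemma}
\begin{proof}
On $X(a,b)$ we have $\sigma=\iota\iota'$, where $\iota(x,y,\epsilon)=(x,y,-\epsilon)$ and $\iota'(x,y,\epsilon)=(-x,-y,\epsilon)$. Both maps have derivative $-\mathrm{Id}$, so they remain conformal isometries under the $SL(2,\R)$ action. The map $\iota$ fixes the zeros. It is the only conformal involution that does so, because stabilisers of points are cyclic. The map $\iota'$ has twelve fixed points, lying over $(\frac12,0)$, $(0,\frac12)$ and $(\frac12,\frac12)$. It is therefore the hyperelliptic involution, which is also unique.

Along a convergent sequence of surfaces, involutions of either kind have a uniformly convergent subsequence. The limit is an isometric involution of the same kind, homotopic to all late terms. This gives existence on $\cG$ and, together with uniqueness, local constancy.
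\end{proof}

\section{Construction of invariant functions}\label{sec:invariant}

Let $(M,\omega)$ be any compact translation surface and let $\alpha\in H^1(M,\R)$. An \emph{$\alpha$-primitive} is a continuous function $u:\hat M\to\R$ such that $u(\xi p)=u(p)+\alpha(\xi)$ for all $\xi\in\pi_1(M)$. Fix $o\in\hat M$ and put
\begin{equation}\label{eq:un}
u_n(p)=\inf_{\xi\in\pi_1(M)}\big(\alpha(\xi)+\|\alpha\|_n\,d_n(p,\xi o)\big).
\end{equation}
Since $|\alpha(\xi)|\le\|\alpha\|_nd_n(o,\xi o)$, we have $u_n(o)=0$. Thus $u_n$ is a finite $\alpha$-primitive, and it is $\|\alpha\|_n$-Lipschitz for $d_n$. The difference $u_{n+1}-u_n$ descends to $M$, vanishes at the image of $o$, and is $(1+e^2)\|\alpha\|_n$-Lipschitz for $d_n$. Hence
\begin{equation}\label{eq:step}
\sup|u_{n+1}-u_n|\le9\Delta_n\|\alpha\|_n.
\end{equation}

\begin{prop}\label{prop:H}
If $\sum_n\Delta_n\|\alpha\|_n<\infty$, then $u_n$ converges uniformly to an $\alpha$-primitive $H$ which is constant on vertical segments, and
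\begin{equation}\label{eq:H}
|H(p)-H(q)|\le\|\alpha\|_n\,d_n(p,q)+18\sum_{k\ge n}\Delta_k\|\alpha\|_k
\end{equation}
for all $n\ge0$ and all $p,q\in\hat M$.
\end{prop}
\begin{proof}
Convergence and \eqref{eq:H} follow by summing \eqref{eq:step}. The diameter is bounded below on unit-area surfaces of a given stratum, so $\|\alpha\|_n\to0$. If $p$ and $q$ lie on a vertical segment, then $d_n(p,q)\to0$, and the right side of \eqref{eq:H} tends to $0$.
\end{proof}

\begin{lemma}\label{lem:nonconstant}
Suppose that $\omega$ has no vertical saddle connection and that $\alpha\neq0$. An $\alpha$-primitive which is constant on vertical segments is not constant on any non-empty open set.
\end{lemma}
\begin{proof}
Consider the set of non-singular points near which the primitive is constant. It is open and invariant under both $\pi_1(M)$ and the vertical flow. Every vertical orbit is dense in $M$, so if this set is non-empty it contains all non-singular points. These form a connected dense subset of $\hat M$. The primitive is then constant, and $\alpha=0$.
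\end{proof}

For the wind-tree model in a generic direction, Proposition \ref{prop:H} applies to $\alpha_1$ and $\alpha_2$, by \eqref{eq:exponents} and $\Delta_n=e^{o(n)}$. Call the resulting primitives $H_1$ and $H_2$. The integer classes $\beta_1,\beta_2,\gamma_1,\gamma_2$ are linearly independent, so
\[
\Lambda=\{(\alpha_1(\xi),\alpha_2(\xi)):\xi\in\pi_1(X_\infty)\}
\]
is a subgroup of finite index in $\Z^2$. The pair $(H_1,H_2)$ descends to a continuous flow-invariant map
\begin{equation}\label{eq:h}
h:X_\infty\to\R^2/\Lambda.
\end{equation}
This is the map in Theorem \ref{thm:fibres}. Up to normalisation it is the invariant function of \cite[Theorem 4.1]{T2}.

\section{Upper bounds for the Hausdorff dimension}\label{sec:upper}

\subsection{Gaps in level sets}
Compactness turns Lemma \ref{lem:nonconstant} into a uniform statement.

\begin{lemma}\label{lem:gaps}
Let $Q\subset\cH$ be a compact set of surfaces without vertical saddle connections, and let $C,\kappa>0$. There is $\eta>0$ with the following property. Let $\omega\in Q$ and $\alpha\ne0$, and let $H$ be an $\alpha$-primitive, constant on vertical segments, such that
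\begin{equation}\label{eq:holder}
|H(p)-H(q)|\le C\|\alpha\|_\omega\,d_\omega(p,q)^\kappa\quad\text{whenever }d_\omega(p,q)\le1.
\end{equation}
Then for every $z\in\R$, every horizontal segment of length $1$ in $\hat M$ contains a closed subsegment of length $\eta$ disjoint from $H^{-1}(z)$.
\end{lemma}
\begin{proof}
Otherwise there are $\omega^j,\alpha^j,H^j,z^j$ as in the statement, and horizontal unit segments $J^j$, such that $H^j$ takes the value $z^j$ on every closed subsegment of $J^j$ of length $1/j$. By (K2), $J^j$ contains the horizontal diameter of a Euclidean disc $B^j$ of radius $\rho_Q$. After passing to a subsequence and applying deck transformations, we may assume that $\omega^j\to\omega\in Q$ and that the centres of the discs converge to a point $p$.

Normalise so that $z^j=0$ and $\|\alpha^j\|_{\omega^j}=1$. By \eqref{eq:holder}, $|H^j|\le Cj^{-\kappa}$ on $J^j$. The same bound holds on $B^j$, since $H^j$ is constant on vertical segments. The functions $H^j$ are equicontinuous, so along a further subsequence $\alpha^j\to\alpha$ with $\|\alpha\|_\omega=1$, and $H^j$ converges locally uniformly to an $\alpha$-primitive $H$.

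Each compact vertical segment of $\omega$ is a limit of vertical segments of $\omega^j$, so $H$ is constant on it. But $H$ vanishes near $p$, which contradicts Lemma \ref{lem:nonconstant}.
\end{proof}

\subsection{Counting the scales with gaps}

\begin{thm}\label{thm:levels}
Under the hypotheses \eqref{eq:hyp}, Proposition \ref{prop:H} applies to $\alpha$. Every bounded subset of a level set of $H$ has upper box dimension at most $2-\delta$, where $\delta>0$ depends only on $K$ and $\lambda-\eps$.
\end{thm}
\begin{proof}
Put $\kappa=(\lambda-\eps)/2$ and apply Lemma \ref{lem:pliss} to
\[
c_k=\log\frac{\|\alpha\|_k}{\|\alpha\|_{k+1}}-\mathbf 1_{\{g_k\omega\notin K\}}-\kappa.
\]
Write $m(n,s)=\#\{n\le k<n+s:g_k\omega\notin K\}$. We obtain a set of \emph{good times} $n$, of lower density at least $\kappa$, such that
\begin{equation}\label{eq:good}
\|\alpha\|_{n+s}\le e^{-\kappa s-m(n,s)}\|\alpha\|_n\quad\text{for all integers }s\ge0.
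\end{equation}

Let $n$ be good. Since $\|\alpha\|_{n+s}\ge e^{-s}\|\alpha\|_n$, we have $m(n,s)\le(1-\kappa)s$. Thus $g_n\omega$ lies in
\[
Q=\big\{\omega'\in\cH:\#\{0\le k<s:g_k\omega'\in K\}\ge\kappa s\text{ for all }s\ge1\big\}.
\]
The set $Q$ is closed, and the case $s=1$ shows that $Q\subset K$, so $Q$ is compact. Its surfaces return to $K$ infinitely often and hence have no vertical saddle connections.

Comparing $g_{n+s}\omega$ with the last earlier visit to $K$ gives $\Delta_{n+s}\le C_Ke^{1+m(n,s)}$. Together with \eqref{eq:good} this yields
\[
\Delta_{n+s}\|\alpha\|_{n+s}\le eC_K\,e^{-\kappa s}\|\alpha\|_n.
\]
In particular $H$ exists. If $e^{-s-1}<d_n(p,q)\le e^{-s}$, then $d_{n+s}(p,q)\le1$, and \eqref{eq:H} at time $n+s$ gives
\[
|H(p)-H(q)|\le\Big(1+\frac{18eC_K}{1-e^{-\kappa}}\Big)e^{-\kappa s}\|\alpha\|_n.
\]
So \eqref{eq:holder} holds on $g_n\omega$, with $C$ depending only on $K$ and $\kappa$. Let $\eta=\eta(K,\kappa)$ be given by Lemma \ref{lem:gaps}, and fix $z\in\R$. In the metric of $\omega$, we have shown that for every good $n$, every horizontal segment of length $e^{-n}$ contains a closed subsegment of length $\eta e^{-n}$ that misses $H^{-1}(z)$.

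Fix a compact horizontal segment $I\subset\hat M$ and an integer $r$ with $2^{-r}\le\eta/4$. Let $N_j$ be the number of closed dyadic subintervals of $I$ of generation $j$ that meet $H^{-1}(z)$. For a large good $n$, put $j(n)=\lfloor\log_2(e^n|I|)\rfloor$. An interval of generation $j(n)$ has length in $[e^{-n},2e^{-n})$, so one of its descendants of generation $j(n)+r$ misses $H^{-1}(z)$. Hence
\[
N_{j(n)+r}\le(2^r-1)N_{j(n)},\qquad\text{while}\quad N_{j+1}\le2N_j\ \text{ for all }j.
\]
The integers $j(n)$ are distinct and have lower density at least $\kappa\log2>\kappa/2$. Using every $r$-th one of them, we get
\[
N_j\le2^j(1-2^{-r})^{\kappa j/(2r)}\quad\text{for all large }j.
\]
Thus $I\cap H^{-1}(z)$ has upper box dimension at most $1-\delta$, where $\delta=\kappa2^{-r}/(2r)$.

Finally, a bounded subset of $\hat M$ is covered by finitely many rectangles. In each of them, $H^{-1}(z)$ is the product of a vertical interval with its trace on the horizontal midline.
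\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
The function $H\bmod1$ descends to a continuous invariant function on $\tilde M$, so it is constant on each orbit closure. A bounded subset of one of its level sets is the image of a bounded subset of $H^{-1}(z+\Z)$ for some $z$. That subset meets only finitely many level sets of $H$, so Theorem \ref{thm:levels} applies.
\end{proof}

\begin{rem}\label{rem:covers}
Let $V\subset H^1(M,\R)$ be a rational subspace whose stable subspace $S$ is non-zero. Consider a cover defined by $\dim V-\dim S$ independent integer classes in $V$, with real span $\Gamma$. If $S\cap\Gamma\ne0$, let $\alpha$ be a non-zero class in it. Otherwise $V=S\oplus\Gamma$, and we let $\alpha$ be the $S$-component of an integer class in $V\setminus\Gamma$. In both cases $\alpha$ has integer periods on the cover, so Theorem \ref{thm:criterion} applies to all Birkhoff and Oseledets generic surfaces. It also applies to $g_t$-periodic surfaces, with $K$ the closed geodesic and $\eps=0$. The periodic case recovers \cite[Corollary 5.7]{T2} and, for $V=E_i$, the main theorem of \cite{T2}.
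\end{rem}

\subsection{Application to the wind-tree model}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
By \eqref{eq:tight} and \eqref{eq:exponents}, Theorem \ref{thm:criterion} applies with $\alpha=\alpha_1$, $\lambda=2/3$, $\eps=1/3$ and $K=K_{1/3}$. The resulting $\delta$ does not depend on $a$, $b$ or the generic direction $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
If $d_0(p,q)\le e^{-n}$, then \eqref{eq:H} gives $|H_1(p)-H_1(q)|\le e^{-2n/3+o(n)}$. So $H_1$ is locally H\"older with every exponent $c<2/3$, and we can use the classical bound for typical level sets of H\"older functions.

Fix a compact set $F\subset\hat X$, a number $s>4/3$, and $c<2/3$ with $s+c>2$. Cover $F$ by $O(r^{-2})$ open balls of radius $r$, and let $N_r(z)$ count those that meet $H_1^{-1}(z)$. Then $\int N_r(z)\,\ud z=O(r^{c-2})$. By Fatou's lemma, $\liminf_{r\to0}r^sN_r(z)=0$ for almost every $z$.

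For $k\ge1$, consider the set of $z$ such that $F\cap H_1^{-1}(z)$ has an open cover $(B_j)$ with $\sum(\operatorname{diam}B_j)^s<1/k$. We have just shown that this set has full measure, and it is open because $F$ is compact. Intersecting over countably many $F,s,k$ and over integer translates, we obtain a dense $G_\delta$ set $Z=Z+\Z\subset\R$ with $\dim_HH_1^{-1}(z+\Z)\le4/3$ for all $z\in Z$.

By Lemma \ref{lem:nonconstant}, $H_1$ maps each ball onto a non-degenerate interval. Hence $H_1^{-1}(Z)$ is a dense $G_\delta$ set. It descends to a dense $G_\delta$ subset of $X_\infty$, and the orbit closure of any point of this subset lies in the image of $H_1^{-1}(z+\Z)$ for some $z\in Z$.
\end{proof}

\section{A lower bound for the Hausdorff dimension}\label{sec:lower}

\subsection{Symmetric cylinders}
Call a closed curve on a surface in $\cG$ \emph{symmetric} if $\sigma_*$ fixes its homology class. Call a cylinder symmetric if its core curve is. Since $\sigma^*\gamma_i=-\gamma_i$, symmetric curves on $X$ lift to closed curves on $X_\infty$. Cylinders of this kind are the source of recurrence in \cite{AH}. We give a direct construction of the ones we need.

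\begin{lemma}\label{lem:cylinder}
Every $X(a,b)$ has a symmetric cylinder. In the direction of slope $1$, the surface $X(\frac12,\frac12)$ decomposes into symmetric cylinders.
\end{lemma}
\begin{proof}
Use the coordinates $x'=(x-\frac a2)/(1-a)$ and $y'=(y-1+\frac b2)/(1-b)$, which preserve the law of reflection in horizontal and vertical walls. Put $A=\frac a{2(1-a)}$ and $B=\frac b{2(1-b)}$. The obstacle centred at $(x,y)=(0,1)$ becomes $[-2A,0]\times[0,2B]$. Below it is the corridor $[-2A,0]\times[-1,0]$, to its right is the corridor $[0,1]\times[0,2B]$, and the free square $[0,1]\times[-1,0]$ joins the two.

Let $m=\lfloor AB\rfloor+1$ and consider the straight path from $(-A,-m)$ to $(1,B)$. It meets the lines $x'=0$ and $y'=0$ at
\[
y'=-\frac{m-AB}{A+1}\in(-1,0)\qquad\text{and}\qquad x'=\frac{m-AB}{B+m}\in(0,1)
\]
respectively. Fold its part with $x'<0$ into the first corridor. This gives a billiard path, avoiding the corners, from the midpoint of a horizontal side to the midpoint of a vertical side. Its endpoints lie on the lines $x=0$ and $y=1$, which are axes of symmetry of the table. The path and its three images under the reflections in these lines form a closed billiard trajectory. The half-turn about $(x,y)=(0,1)$ preserves this trajectory and its orientation. The corresponding closed geodesic on $X$ is therefore symmetric.

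Now let $a=b=\frac12$. For $|x|<\frac14$, the trajectory leaving $(x,\frac14)$ in direction $(1,1)$ reflects at $(\frac34,1-x)$, $(-x,\frac74)$ and $(-\frac34,1+x)$, and then closes up. It is preserved by the same half-turn. Every line of slope $\pm1$ meets an obstacle, so every regular trajectory with these slopes is of this form, up to a symmetry of the table.
\end{proof}

\begin{defn}
Let $p$ be a point of a surface in $\cG$. A number $s\ne0$ is a \emph{return at $p$} if $\psi_sp=\varphi_tp$ for some $t$, and the loop formed by these two segments is symmetric.
\end{defn}

Suppose that $s$ is a return at $p$ on $g_t\omega$, where $\omega=r_{\pi/2-\theta}X(a,b)$. Then $e^{-t}s$ is a return at $p$ on $\omega$. For every lift $\tilde p\in X_\infty$, the point $\psi_{e^{-t}s}\tilde p$ therefore lies on the vertical orbit of $\tilde p$.

\begin{lemma}\label{lem:returns}
\leavevmode
\begin{enumerate}[(a)]
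\item For all $a,b$ there are $L>1$ and an open set $U\subset\cG$ meeting $\cN(a,b)$ with the following property. On each surface in $U$, every horizontal segment of length $L$ contains a subsegment of length $1/L$ whose points have a common return $s$ with $1/L\le|s|\le L$.
\item There are $L>1$ and a non-empty open set $U\subset\cG$ with the following property. On each surface in $U$, the midpoint of every horizontal segment of length $1$ has a return $s$ with $1/L\le|s|\le L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a symmetric cylinder \emph{steep} if its core has holonomy $(-s,\ell)$ with $\ell>0$ and $0<s<w/2$, where $w$ is the length of a horizontal chord across the cylinder. If $p$ is in the left half of a chord, then $\varphi_\ell p=\psi_sp$. Both segments stay in the cylinder and form a loop homotopic to the core, so $s$ is a return at $p$. Likewise $-s$ is a return on the right half. By Lemma \ref{lem:sigma}, a steep cylinder remains steep under small deformations in $\cG$.

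(a) Apply to $X(a,b)$ an element of $SL(2,\R)$ that makes a symmetric cylinder vertical and a direction without saddle connections horizontal. Then apply a small shear $(x,y)\mapsto(x-cy,y)$ with $c>0$. The resulting surface $\omega^*\in\cN(a,b)$ has a steep cylinder and no horizontal saddle connection.

On $\omega^*$, every non-singular point is joined to the interior of the cylinder by a horizontal segment. Such a segment persists under small changes of the point and of the surface. Fix a compact neighbourhood $K$ of $\omega^*$. By compactness there are $L_0$ and a neighbourhood $U\subset K\cap\cG$ of $\omega^*$ in $\cG$ such that, on surfaces in $U$, every point at distance at least $\rho_K$ from the singular points is joined to the interior of the cylinder by a horizontal segment of length at most $L_0$. Shrink $U$ so that the cylinder stays steep, with $s$ and $w$ within a factor of $2$ of their values $s^*,w^*$ at $\omega^*$. By (K2), every horizontal segment of length $2L_0+4w^*+1$ contains a full chord. The left half of this chord gives (a) for large $L$.

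(b) By Lemma \ref{lem:cylinder}, a rotation and a small shear of $X(\frac12,\frac12)$ give a surface $\omega^*\in\cG$ that decomposes into steep cylinders. Let $\omega^j\to\omega^*$ in $\cG$, let $p_j$ be the midpoint of a horizontal unit segment of $\omega^j$, and suppose that $p_j\to p$. It suffices to show that, along a subsequence, $p_j$ has a return converging to $\pm s$, where $(-s,\ell)$ is the holonomy of one of these cylinders.

Suppose first that $p$ is non-singular. It lies in the left or right half of a closed chord, so it has a return $\pm s$. When slightly prolonged, the vertical and horizontal segments of this return cross transversally. The crossing persists for $(\omega^j,p_j)$ and gives a homotopic loop.

Suppose now that $p$ is singular. The horizontal separatrices cut a small disc around $p$ into upper and lower half-discs. For large $j$ the point $p_j$ is in the interior of one of the half-discs of $\omega^j$, because it is the midpoint of a horizontal unit segment. We may assume that it is always the same half-disc, and that this is an upper one; for a lower one, reverse both directions below.

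On $\omega^*$, consider the upward separatrix in this half-disc and the rightward separatrix that bounds it. The closed quadrant between them contains no ray parallel to $(-s,\ell)$. So it lies in one cylinder, with $p$ on the left boundary, and the two separatrices cross after lengths $\ell$ and $s$. The upward and rightward rays from $p_j$ stay in the open half-disc until they leave the disc. They therefore miss $p$, and their initial parts converge to the two separatrices up to and beyond the crossing. For large $j$ they cross as well, forming a loop homotopic to the core.
\end{proof}

\subsection{Branching along an orbit}
Returns at many scales produce a Cantor set, whose dimension we estimate as follows.

\begin{lemma}\label{lem:branching}
Let $L>1$ and $r_k=e^{-t_k}$, where $t_{k+1}-t_k\ge\log(10L^2)$ and $\limsup t_k/k\le C_0$. Let $\chi_1,\chi_2,\dots$ be independent and uniform in $\{0,1\}$. Fix $x_0\in\R$ and put $x_k=x_{k-1}+\chi_ks_k$, where $s_k$ is a function of $x_0,\dots,x_{k-1}$ such that either $s_k=0$ or $r_k/L\le|s_k|\le Lr_k$. Let $A_k=\#\{j\le k:s_j\ne0\}$, and suppose that $\liminf A_k/k\ge c$ almost surely. Then the closure of the set of all possible values of the $x_k$ has Hausdorff dimension at least $c\log2/C_0$.
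\end{lemma}
\begin{proof}
The law $\mu$ of $x_\infty=\lim x_k$ is carried by this closure. If two realisations of the sequence first differ at an index $j\le k$, then the distance between their limits is at least
\[
\frac{r_j}L-2L\sum_{i>j}r_i\ge\frac{7r_j}{9L}>\frac{r_k}{2L}.
\]
A realisation of $(x_1,\dots,x_k)$ has probability $2^{-A_k}$. Hence $\mu(B(x_\infty,r))\le2^{-A_k}$ for $r_{k+1}/(2L)<r\le r_k/(2L)$, and almost surely
\[
\liminf_{r\to0}\frac{\log\mu(B(x_\infty,r))}{\log r}\ge\liminf_{k\to\infty}\frac{A_k\log2}{t_{k+1}+\log(2L)}\ge\frac{c\log2}{C_0}.
\]
The mass distribution principle finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Each $\nu\in\cP$ gives positive mass to a set $U$ as in Lemma \ref{lem:returns}(a). The function $\nu\mapsto\nu(U)$ is lower semicontinuous and $\cP$ is compact, so finitely many such sets suffice. Thus for all $a,b$ we can choose $(U,L)$ with $\nu_{a,b}(U)\ge m_0$ and $L\le L_1$, where $m_0,L_1>0$ are absolute constants.

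Let $\theta$ be generic. The times $t$ with $g_t\omega\in U$ have lower density at least $m_0$. Put $G=\log(10L^2)$. Choose a large such time $t_1$. Given $t_k$, choose such a time $t_{k+1}\ge t_k+G$ within $1$ of the infimum of all possible choices. The geodesic spends time at most $G+1$ in $U$ between $t_k$ and $t_{k+1}$, so
\[
\limsup_{k\to\infty} t_k/k\le C_0:=(G+1)/m_0.
\]
Put $r_k=e^{-t_k}$. Fix a compact horizontal segment $I\subset X_\infty$, identify it with a real interval, and assume that $t_1$ is so large that $|I|\ge3Lr_1$.

Given $x_0\in J_0=I$, we define the steps $s_k$ of Lemma \ref{lem:branching} together with intervals $J_k\subset I$ such that $x_k\in J_k$ and $|J_k|\ge3Lr_{k+1}$. Cut $J_{k-1}$ into equal blocks of length between $3Lr_k$ and $6Lr_k$. By Lemma \ref{lem:returns}(a) for $g_{t_k}\omega$, the middle third of each block contains an \emph{active} interval of length $r_k/L$, whose points have a common return $s$ with $r_k/L\le|s|\le Lr_k$. We make these choices depend only on $k$ and $J_{k-1}$.

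The active interval cuts its block into three pieces, each of length at least $r_k/L\ge3Lr_{k+1}$. Let $P_k$ be the piece containing $x_{k-1}$. Put $s_k=s$ if $P_k$ is active and $s_k=0$ otherwise, and set
\[
x_k=x_{k-1}+\chi_ks_k,\qquad J_k=P_k+\chi_ks_k\subset J_{k-1}.
\]
By induction, $J_{k-1}$ and $s_k$ are functions of $x_0,\dots,x_{k-1}$. By the definition of a return, every $x_k$ lies on the vertical orbit of $x_0$ in $X_\infty$.

Now let $x_0$ be uniform in $I$ and independent of the $\chi_k$. Given $P_1,\chi_1,\dots,P_{k-1},\chi_{k-1}$, the point $x_{k-1}$ is uniform in $J_{k-1}$, again by induction. So the conditional probability that $P_k$ is active is at least $1/(6L^2)$. The strong law of large numbers for bounded martingale differences gives $\liminf A_k/k\ge1/(6L^2)$ almost surely. By Fubini's theorem, Lemma \ref{lem:branching} applies for almost every fixed $x_0$. The orbit closure of such a point meets $I$ in a set of dimension at least
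\[
\frac{m_0\log2}{6L_1^2\,(1+\log(10L_1^2))}.
\]
The orbit closure contains the product of this set with a short vertical interval, which adds at least $1$ to the dimension. Countably many flow boxes over such segments $I$ cover the non-singular points of $X_\infty$. This proves the first assertion.

If $[\Q(a,b):\Q]>2$, then $\nu_{a,b}=\nu_\cG$. Choose the times $t_k$ as above, using the pair $(U,L)$ of Lemma \ref{lem:returns}(b) and $m_0=\nu_\cG(U)>0$. Let $x_0$ be any regular point and let $I$ be a horizontal segment centred at $x_0$. Take $t_1$ so large that $|I|\ge10Lr_1$. Since $L\sum_kr_k\le2Lr_1$, each point $x_{k-1}$ of the construction is the midpoint of a subsegment of $I$ of length $r_k$. It therefore has a return $s_k$ with $r_k/L\le|s_k|\le Lr_k$. Lemma \ref{lem:branching} now applies with $c=1$, and we conclude as before.

Taking for $\delta$ the smallest of the constants found here and in part (i) completes the proof of Theorem \ref{thm:main}.
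\end{proof}

\section{Orbit closures and ergodic measures in a fibre}\label{sec:fibres}

Throughout this section $\theta$ is generic, $\omega=r_{\pi/2-\theta}X(a,b)$, and $h$ is the map \eqref{eq:h}.

\subsection{Times with control in both directions}
We first find times at which the classes $\alpha_i$ contract uniformly in the future and the classes $\gamma_i$ contract uniformly in the past.

\begin{lemma}\label{lem:twosided}
There are a compact set $K$ and a constant $C$, independent of $a,b,\theta$, such that for infinitely many $n$ we have $g_n\omega\in K$ and, for $i=1,2$,
\begin{gather}
\sum_{k\ge n}\Delta_k\|\alpha_i\|_k\le C\|\alpha_i\|_n,\qquad
\sum_{0\le k<n}\Delta_k\|\gamma_i\|_k\le C\|\gamma_i\|_n,\label{eq:sums}\\
\|x\alpha_i\|_n+\|y\gamma_i\|_n\le C\|x\alpha_i+y\gamma_i\|_n\quad\text{for all }x,y\in\R.\label{eq:angle}
\end{gather}
\end{lemma}
\begin{proof}
Let $\eps=10^{-3}$ and $K=K_\eps$. For $\omega'\in\cG$, let $V_{\omega'}$ be the symplectic complement of the span of $[\Re\omega']$ and $[\Im\omega']$. Since $\sigma$ preserves $\omega$ and acts by $-1$ on $E_i$, we have $E_i\subset V_{g_t\omega}$ for all $t$. For an integer $T\ge1$ define the continuous function
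\[
F_T(\omega')=\frac1T\max_{0\ne\zeta\in V_{\omega'}}\left|\log\frac{\|\zeta\|_{g_T\omega'}}{\|\zeta\|_{\omega'}}\right|\in[0,1].
\]
By Theorem \ref{thm:known} and the Oseledets theorem, $F_T\to2/3$ almost everywhere for each $\nu\in\cP$. So there is $T\ge2/\eps$ with $\int(F_T-\frac23)^+\,\ud\nu_{a,b}<\eps$. This is an open condition on the measure, and $\cP$ is compact, so $T$ can be taken from a finite list that does not depend on $a,b$.

Let $l_k$ be one of the four sequences $\log\|\gamma_i\|_k$ and $-\log\|\alpha_i\|_k$, and put $y_k=(l_{k+T}-l_k)/T\in[-1,1]$. Telescoping gives
\begin{equation}\label{eq:telescope}
\Big|\sum_{k=m}^{m'-1}y_k-(l_{m'}-l_m)\Big|\le T\qquad(0\le m\le m').
\end{equation}
By \eqref{eq:exponents}, the averages of $y_k$ tend to $2/3$. Moreover $y_k\le F_T(g_k\omega)\le F_T(g_t\omega)+2/T$ for $t\in[k,k+1]$. By Birkhoff genericity, the averages of $(y_k-\frac23)^+$ have upper limit at most $2\eps$. The same then holds for $(\frac23-y_k)^+$, so $\{k:y_k<\frac12\}$ has upper density at most $12\eps$.

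Call $k$ \emph{bad} if $g_k\omega\notin K$ or if $y_k<\frac12$ for one of the four sequences. The bad integers have upper density at most $49\eps$. Apply Lemma \ref{lem:pliss} to $c_k=1-10\cdot\mathbf 1_{\{k\text{ bad}\}}$. Both sets in that lemma have lower density at least $1-490\eps>\frac12$, so infinitely many $n$ lie in both. Such an $n$ is not bad, and at most one tenth of the integers in any interval $[m,n)$ or $[n,m)$ are bad.

Comparison with a nearest visit to $K$ gives $\Delta_k\le C_Ke^{1+|k-n|/10}$ for all $k\ge0$. On the intervals just mentioned, $y_k$ has average at least $\frac9{10}\cdot\frac12-\frac1{10}=0.35$. So \eqref{eq:telescope} gives
\[
\|\alpha_i\|_k\le e^{T-0.35(k-n)}\|\alpha_i\|_n\quad(k\ge n),\qquad
\|\gamma_i\|_k\le e^{T-0.35(n-k)}\|\gamma_i\|_n\quad(k\le n).
\]
Summing geometric series proves \eqref{eq:sums}.

For \eqref{eq:angle}, suppose that $\|x\alpha_i+y\gamma_i\|_n=1$, and put $A=\|x\alpha_i\|_n$ and $B=\|y\gamma_i\|_n$. Then $A\le B+1$. Since $n$ is not bad,
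\[
e^{T/2}B-e^{-T/2}A\le\|x\alpha_i+y\gamma_i\|_{n+T}\le e^T.
\]
These two inequalities bound $A+B$ in terms of $T$.
\end{proof}

\subsection{Covering a fibre by rectangles}

\begin{prop}\label{prop:rectangles}
There are absolute constants $D\in\N$ and $\rho>0$ with the following property. For infinitely many $n$, any given finite subset of a fibre of $h$ is covered by $D$ rectangles in $X_\infty$ of width at most $e^{-n}$ and height at least $\rho e^n$.
\end{prop}
\begin{proof}
By the definition of $\Lambda$, the given points have lifts $p_0,\dots,p_N\in\hat X$ at which $(H_1,H_2)$ takes the same value. Let $n$ be a large time given by Lemma \ref{lem:twosided}. All implied constants below are absolute; in particular they do not depend on $N$.

Cover $(X,g_n\omega)$ by at most $C_K$ rectangles as in (K1). For $\omega$ they have width at most $e^{-n}$ and height at least $\rho_Ke^n$. For each such rectangle $R$, fix a lift $\hat R$ within $d_n$-distance $C_K$ of $p_0$. For each $j$ choose $R_j$ and $\xi_j\in\pi_1(X)$ with $p_j\in\xi_j\hat R_j$. Then
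\[
d_n(\xi_jp_0,p_j)\le C_K+2.
\]
The image of $\xi_j\hat R_j$ in $X_\infty$ is determined by $R_j$ and the pair $(\gamma_1(\xi_j),\gamma_2(\xi_j))$. So it is enough to show that this pair takes $O(1)$ values.

Since $H_i(p_0)=H_i(p_j)$, the estimates \eqref{eq:H} and \eqref{eq:sums} give
\[
|\alpha_i(\xi_j)|=|H_i(\xi_jp_0)-H_i(p_j)|=O(\|\alpha_i\|_n).
\]
Next let $v_k$ be the $\gamma_i$-primitives defined by \eqref{eq:un}. By \eqref{eq:step} and \eqref{eq:sums}, $\sup|v_n-v_0|=O(\|\gamma_i\|_n)$. Therefore
\begin{align*}
|\gamma_i(\xi_j)|&\le|v_n(\xi_jp_0)-v_n(p_j)|+|v_n(p_j)-v_n(p_0)|\\
&\le O(\|\gamma_i\|_n)+|v_0(p_j)-v_0(p_0)|.
\end{align*}
The last term does not depend on $n$, so it is at most $\|\gamma_i\|_n$ for all $j$ once $n$ is large. With \eqref{eq:angle} we conclude that
\begin{equation}\label{eq:dual}
|\zeta(\xi_j)|=O(\|\zeta\|_n)\quad\text{for all }\zeta\in E_1\cup E_2.
\end{equation}

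Apply $(1-\tau_h^*)(1+\tau_v^*)$ and $(1+\tau_h^*)(1-\tau_v^*)$ to the basis in (K3) for $g_n\omega$. Since $\tau_h$ and $\tau_v$ are isometries, this gives twenty integer classes in $E_1\cup E_2$, of norm at most $4C_K$, which span $E_1\oplus E_2$. By \eqref{eq:dual}, their values on $\xi_j$ are integers of size $O(1)$. These values determine $\gamma_1(\xi_j)$ and $\gamma_2(\xi_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibres}]
(i) Take $D+1$ regular points in one fibre. By Proposition \ref{prop:rectangles}, some two of them, say $p$ and $q$, lie for infinitely many $n$ in a common rectangle of width at most $e^{-n}$ and height at least $\rho e^n$. The orbit of each crosses this rectangle from bottom to top, and so passes within $e^{-n}$ of the other point. Thus each of $p,q$ lies in the orbit closure of the other. By continuity of the flow at regular points, their orbit closures coincide.

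(ii) An ergodic measure is carried by one fibre because $h$ is invariant. Let $\mu_0,\dots,\mu_D$ be non-zero conservative ergodic invariant Radon measures on the same fibre. Fix $0\le f_0\in C_c(X_\infty)$ with $\mu_j(f_0)>0$ for all $j$, and scale so that $\mu_j(f_0)=1$. Apply Hopf's ratio ergodic theorem in both time directions. By separability, there is a regular point $p_j$ in the fibre such that
\begin{equation}\label{eq:hopf}
\int_Sf\Big/\int_Sf_0\longrightarrow\mu_j(f)\quad\text{for all }f\in C_c(X_\infty),
\end{equation}
as $S$ runs through orbit segments that contain $p_j$ and have length tending to infinity.

As in (i), two of these points, $p_i$ and $p_j$, share a rectangle for infinitely many $n$. Let $S_n\ni p_i$ and $S_n'\ni p_j$ be the vertical segments that cross it. Given $f\in C_c(X_\infty)$, choose $0\le f_1\in C_c(X_\infty)$ equal to $1$ on the $1$-neighbourhood of the support of $f$. Uniform continuity of $f$, and \eqref{eq:hopf} for $f_1$, give
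\[
\Big|\int_{S_n}f-\int_{S'_n}f\Big|=o\Big(\int_{S_n}f_1\Big)=o\Big(\int_{S_n}f_0\Big).
\]
Applying this to $f$ and to $f_0$ shows that the ratios in \eqref{eq:hopf} have the same limit along $S_n$ and $S_n'$. Hence $\mu_i=\mu_j$, and the fibre carries at most $D$ conservative ergodic measures up to scaling.

An ergodic measure that is not conservative is totally dissipative. Almost every orbit then spends finite time in each compact set, so it leaves every compact set in both directions and is a closed subset of $X_\infty$. By (i), the fibre contains at most $D$ such orbits. The measure is therefore a multiple of arc length on one of them. This accounts for at most $D$ further measures.
\end{proof}

\end{document}
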